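\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
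\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bb}[1]{[\![#1]\!]}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nonlinear stability of expanding vacuum bubbles in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thin-wall bubble of Coleman and De Luccia joins two de Sitter spaces along a wall of positive tension.
We prove that it is future stable as a solution of the Einstein equations with Israel's junction conditions.
No symmetry is assumed, and the tension and the two positive cosmological constants are arbitrary.
Small smooth perturbations exist globally and are future geodesically complete. Their Weyl curvature and the
tracefree second fundamental form of their wall decay exponentially. We treat the curvature as a Maxwell type
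field whose interface law supplies the trace regularity needed to move the wall.
\end{abstract}

\maketitle

\section{Introduction}

A first order phase transition in cosmology proceeds through bubbles of one vacuum which expand into another one.
A thin transition layer is modelled by a timelike hypersurface at which the metric satisfies Israel's junction
conditions \cite{Is}. The basic solution is the bubble of Coleman and De Luccia \cite{CD}. For positive cosmological
constants it consists of two pieces of de Sitter space, glued along a uniformly accelerating sphere. Spherically
symmetric walls obey an ordinary differential equation, see \cite{BKT} and \cite{BGG}, and linear perturbations of walls
and bubbles were studied in \cite{GV}, \cite{KIF} and \cite{TS}. To our knowledge it has remained open whether the bubble is
stable under the full nonlinear evolution.

The closest nonlinear results cover either gravity or the wall. De Sitter space without a wall is stable by the work of
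Friedrich \cite{Fr}, see also \cite{Ri}. Wong \cite{Wo} proved the stability of an expanding wall in a fixed Minkowski
background. For the Einstein equations with a timelike boundary one has the local theories of \cite{FN}, \cite{FS} and
\cite{AA}, where the umbilic boundary of \cite{FS} corresponds to a wall with reflection symmetry. Global solutions with a
totally geodesic boundary were recently obtained in \cite{Su}. The type of matter is important, since instabilities of
self-gravitating fluid shells were found in \cite{PSP}.

In this paper we prove the stability of the bubble for the coupled system
\begin{equation}\label{eq:einstein}
\begin{aligned}
\operatorname{Ric}(g_\pm)&=\Lambda_\pm g_\pm &&\text{in } M^\pm,\\
h_+=h_-=:h,\qquad K^+-K^-&=-\sigma h &&\text{on } \Gamma.
\end{aligned}
\end{equation}
Here the four-dimensional regions $M^\pm$ have the common timelike boundary $\Gamma$, whose unit normal $n$ points into $M^+$.
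The fundamental forms of $\Gamma$ are $h_\pm$ and $K^\pm=g_\pm(\nabla n,\cdot)$, and $\sigma$ is $4\pi G$ times the tension.
We fix arbitrary numbers $\sigma>0$ and $\Lambda_\pm>0$. For smooth compatible data close to those of the bubble,
Theorem~\ref{thm:main} states that
\begin{enumerate}
\item[(1)] the system \eqref{eq:einstein} has a global solution, which stays uniformly close to the bubble,
\item[(2)] the Weyl tensor $W$ and the tracefree part $K$ of $K^\pm$ decay like $\e^{-(1-\delta)t}$ for any given $\delta>0$,
where $t$ counts the e-folds of the expansion,
\item[(3)] the spacetime and the wall are future geodesically complete.
\end{enumerate}

There are two main obstacles. First, the wall is driven by the trace of the curvature, and it makes the curvature jump by
$\sigma K$. If one estimates these two effects separately, derivatives are lost. Second, the conformal method of \cite{Fr} does not
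turn the problem into a regular one on a finite time interval, since the rescaled jump condition is singular where the wall
reaches infinity.

Our starting point is the work \cite{SS} of Schnaubelt and Spitz on quasilinear Maxwell equations with absorbing boundary conditions,
which builds on \cite{Sp}. There the boundary law converts the energy flux into the control of a trace at the full order of regularity.
One differentiates only along the boundary, and recovers the derivatives across it from the curl and divergence equations.
We transfer this scheme to the Bianchi equations. Here the flux into the wall is the derivative of a wall energy $\sigma\int|K|^2$,
so that the jump of the curvature is controlled without loss. The total energy is almost nonincreasing while the volume grows
exponentially, and this yields the decay. We also take from \cite{SS} the separation of constants in the fixed point argument.
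Frame formulations based on the Bianchi equations are due to Friedrich, see \cite{FN}, and they were combined with a free boundary
in \cite{MS}. An energy for the Codazzi equations of a wall was used in \cite{Wo}.

In Section~\ref{sec:aux} we rewrite \eqref{eq:einstein} as a first order system for $(W,K)$, coupled to ordinary differential
equations for a frame and a connection. Section~\ref{sec:lin} contains the linear estimates. The local theories cited above do not
cover \eqref{eq:einstein}, and we need a continuation criterion in our gauge. We therefore derive the necessary local results in
Section~\ref{sec:local}. The core of the paper is Section~\ref{sec:global}, where we establish bounds that are uniform in time.
The main theorem is then deduced in the last section.

\section{Auxiliary results and notation}\label{sec:aux}

Let $\Sigma$ be the unit sphere in $\RR^4$ and $z=\sin x$ its last coordinate. We set $\Sigma^\pm=\{\pm z\ge0\}$ and $S=\{z=0\}$. For a time
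interval $I$ we take $M^\pm=I\times\Sigma^\pm$ and $\Gamma=I\times S$. A field is called \emph{smooth} if it is smooth on each of the two
closed sides, and $[f]=f_+-f_-$ is its jump at $\Gamma$. It is \emph{flat} if it vanishes to infinite order at the initial time.
Greek indices run from 0 to 3, and $a,b,c,d$ from 0 to 2.

We introduce the numbers
\[ c_\pm=\mp\frac\sigma2+\frac{\Lambda_+-\Lambda_-}{6\sigma},\qquad H=\Big(c_\pm^2+\frac{\Lambda_\pm}3\Big)^{1/2}>|c_\pm|,\]
where $H$ does not depend on the sign. The future half of the \emph{bubble} is given by
\[ \bar g=\Omega^{-2}(-d\tau^2+g_{\Sigma}),\qquad \Omega=H\cos\tau-c_\pm z,\qquad 0\le\tau<\tau_*:=\arccos(c_\pm z/H),\]
with the round metric $g_\Sigma$. It has the constant curvature $\Lambda_\pm/3$. Its wall has the curvature $H^2$ and satisfies $K^\pm=c_\pm h$.
We use the time $t\ge0$ defined by
\[ \tau=(1-r)\tau_*,\qquad r=\e^{-t}.\]
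Since $|\nabla\tau_*|<1$, the level sets of $t$ are uniformly spacelike. The functions $\Omega/r$ and $N:=r\tau_*/\Omega$ are positive and smooth in
$(r,p)\in[0,1]\times\Sigma^\pm$, and $N^{-1}\partial_t$ is a unit vector. We note that
\begin{equation}\label{eq:N}
N^{-2}=H^2-c_\pm^2z^2\qquad\text{at } r=0 .
\end{equation}

\emph{Initial data} consist of Riemannian metrics $g^0_\pm$ and symmetric tensors $k_\pm$ on $\Sigma^\pm$ and of functions $\eta_\pm$ on $S$.
Smooth Lorentzian metrics $g_\pm$ with timelike wall \emph{induce} these data if $g_\pm^0$ and $k_\pm$ are the fundamental forms of
$\{0\}\times\Sigma^\pm$ and its future unit normal $\nu_\pm$ satisfies $g(\nu_\pm,n)=\sinh\eta_\pm$. If they also solve \eqref{eq:einstein}, they
form a \emph{development}. The data are \emph{compatible} if they are induced by some metrics solving \eqref{eq:einstein} up to flat errors.
This necessary condition comprises the vacuum constraints and the corner conditions on $S$, cf.\ \cite{FS}.

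We work in the Lorentzian bundle $V=\RR e_0\oplus T\Sigma$ with orthonormal frames $e_\mu$, where $e_3=\partial_x$ near $S$. The symbols $\partial_i$
denote spatial derivatives with respect to the Levi-Civita connection of $g_\Sigma$, and connection forms are taken relative to it. We fix a
cut-off $\zeta(x)$ supported in $|x|<\frac12$ and equal to 1 near 0. Fields on $S$ are extended to $|x|<\frac12$ along the meridians.
A \emph{coframe} is an invertible $V$-valued one-form $\theta$. It defines a metric $g$, and the dual vector fields are again called $e_\mu$.
Metric connections on $V$ are denoted by $\omega$ or $\nabla$. For the bubble we have $\bar\theta=\Omega^{-1}(d\tau,\mathrm{id})$ and
\begin{equation}\label{eq:backgr}
\bar\omega^\mu{}_\nu=\bar\theta^\mu v_\nu-\bar\theta_\nu v^\mu,\qquad v_\mu=-e_\mu(\log\Omega)=e_\mu(t)+O(r).
\end{equation}
A coframe is \emph{admissible} if $\theta(\partial_t)=Ne_0$, it has the orientation of $\bar\theta$, the time slices are spacelike, and its two
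pullbacks to $\Gamma$ are the same form $\vartheta$ with $\vartheta^3=0$. Then $e_3=n$ on $\Gamma$. We put $\hat\theta=r\theta(\partial_i)$. For the bubble,
$\hat\theta$ stays in a compact set of admissible values for all $t\ge0$.

To describe the curvature we use the matrices
\[ s^0=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad s^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad s^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
s^3=\ii J,\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
The group $SL(2,\CC)$ covers the Lorentz group in such a way that $\langle\psi,s^\mu\psi\rangle$ is a vector for $\psi\in\CC^2$.
The stabilizer of $e_3$ is $SL(2,\RR)$. Let
\[ \cS=\CC^2\otimes\Sym^3\CC^2=\Sym^4\CC^2\oplus\Sym^2\CC^2 \]
with its standard Hermitian product, and let $P$ be the projection onto the second summand. The above matrices act on the first factor of $\cS$.
Weyl tensors $W$ correspond to elements $\ph$ of $\Sym^4\CC^2$. The tensor $E_{ab}=-W_{3a3b}$ is tracefree and symmetric. We normalize the
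correspondence so that $E$ determines $\re\ph$ and the components $W_{a3bc}$ determine $\im\ph$. Tracefree symmetric tensors on $\Gamma$ are identified
with $\Sym^4\RR^2$ by $E=\re\ph$. For a metric connection $\varpi$ on $\Gamma$ with derivative $D$, we set
\[ \DD=s^\mu\nabla_\mu=J(\gamma^a\nabla_a+\ii\nabla_3),\qquad \cC=\gamma^aD_a,\qquad \gamma^a=J^{-1}s^a .\]
The real matrices $\gamma^a$ satisfy the Clifford relations of signature $(-,+,+)$. With
$(X\odot Y)_{abcd}=X_{ac}Y_{bd}+X_{bd}Y_{ac}-X_{ad}Y_{bc}-X_{bc}Y_{ad}$, we further define
\begin{align*}
G&=(E_\pm+c_\pm K)\odot h+\tfrac12K\odot K+\tfrac12H^2\,h\odot h,\\
C_{abc}&=D_bK_{ac}-D_cK_{ab}-W_{a3bc}.
\end{align*}
Observe that $G$ does not depend on the side if and only if $[E]=\sigma K$.

\begin{lem}\label{lem:alg}
The cyclic sum $\nabla_{[\lambda}W_{\mu\nu]\alpha\beta}$ and $\DD\ph$ are related by a fixed linear isomorphism, and so are $C$ and $\cC K-\im\ph$.
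For a solution of \eqref{eq:einstein} we have $K^\pm=K+c_\pm h$ with tracefree $K$, the curvature of $h$ is $G$, and the pair $(\psi,\kappa)=(\ph,K)$ satisfies
\begin{equation}\label{eq:dirac}
\DD\psi=0\ \text{ in } M^\pm,\qquad \cC\kappa=\im\psi\ \text{ and }\ [\psi]=\sigma\kappa\ \text{ on }\Gamma.
\end{equation}
\end{lem}
\begin{proof}
The first claim is the spinor form of the Bianchi equation, see Section~4.10 of \cite{PR}. The space $\RR^3\otimes\Sym^4\RR^2$ contains $\Sym^2\RR^2$ and
$\Sym^4\RR^2$ once. So $P\cC K$ and $(1-P)\cC K$ are multiples of the divergence and the symmetric curl of $K$ by Schur's lemma. Neither multiple
vanishes, since the Clifford algebra has no invariant subspace of dimension five and $\gamma^0$ is invertible. Hence $C$ corresponds to $\cC K-\beta\im\ph$
for a constant $\beta$. To find $\beta$, we take the linearized plane wave $\cos(t-x)(dy_1^2-dy_2^2)$ on Minkowski space and the planes
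$x=\mathrm{const}$. Here $E=\partial_xK$, and the real part of $J^{-1}\DD\ph=0$ reads $\partial_x\im\ph=\cC E$. Thus $\im\ph=\cC K\ne0$ and $\beta=1$.

For a solution, write $K^\pm=K+c_\pm'h$. The twice contracted Gauss equation says that $6c_\pm'^2+2\Lambda_\pm-|K|^2$ is the scalar curvature of $h$.
Together with $[c']=-\sigma$, this gives $c'_\pm=c_\pm$. The full Gauss equation now shows that the curvature of $h$ equals $G$ on both sides, whence
$[\re\ph]=\sigma K$. The Codazzi equation is $C=0$, so that $\im\ph=\cC K$ on both sides.
\end{proof}

In the reduced problem we let $\psi$ take values in all of $\cS$ and $\kappa$ in its real subspace. Then \eqref{eq:dirac} is a determined system which
contains both the curl and the divergence equations. We write $u=(\psi,\kappa)$, $\ph=(1-P)\psi$, $\chi=P\psi$ and $K=(1-P)\kappa$, and always
require $[\psi]=\sigma\kappa$. The torsion and the curvature defect are the two-forms
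\[ \Theta=d^\omega\theta,\qquad \Delta=R(\omega)-\tfrac{\Lambda_\pm}3\,\theta\wedge\theta-\cW,\qquad
\cW^{\mu\nu}=\tfrac12W^{\mu\nu}{}_{\alpha\beta}\,\theta^\alpha\wedge\theta^\beta .\]
We regard $G$ and $C^a=\frac12C^a{}_{bc}\vartheta^b\wedge\vartheta^c$ as two-forms on $\Gamma$. Let $\mathsf j(X)\in\mathfrak{so}(1,3)$ have the entries
$\mathsf j(X)^a{}_3=X^a$ and $\mathsf j(X)^a{}_b=0$. Our gauge is
\begin{equation}\label{eq:gauge}
\theta(\partial_t)=\vartheta(\partial_t)=Ne_0,\qquad \varpi(\partial_t)=0,\qquad \omega(\partial_t)=\bar\omega(\partial_t)+\zeta N\,\mathsf j(K^\cdot{}_0).
\end{equation}
Denoting the contraction with $\partial_t$ by $\iota$, we determine the spatial components $q$ of $(\theta,\omega,\vartheta,\varpi)$ from
\begin{equation}\label{eq:ode}
\begin{aligned}
\iota\, d^\varpi\vartheta&=0,\qquad &\iota(R(\varpi)-G)&=0 &&\text{on }\Gamma,\\
\iota\Theta&=0,\qquad &\iota\Delta&=\zeta\,\mathsf j(\iota C) &&\text{in } M^\pm .
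\end{aligned}
\end{equation}
The \emph{reduced system} consists of \eqref{eq:dirac}, \eqref{eq:gauge} and \eqref{eq:ode}. For given $u$, the equations \eqref{eq:ode} are ordinary
differential equations for $q$, first on $\Gamma$ and then in $M^\pm$. We assume that initially the pullbacks to $\Gamma$ fulfill
\begin{equation}\label{eq:match}
\theta^a=\vartheta^a,\quad\theta^3=0,\quad\omega^a{}_b=\varpi^a{}_b,\quad\omega^a{}_3=(K^a{}_b+c_\pm\delta^a_b)\vartheta^b .
\end{equation}
These identities then persist. In fact, the right-hand sides solve the pullback of the second line of \eqref{eq:ode}. For $\Theta^a$ and $\Delta^{ab}$ this
is the first line, for $\Theta^3$ it is the symmetry of $K$, and for $\Delta^{a3}$ it is the reason for the term $\iota C$.

\begin{lem}\label{lem:gauge}
Near the initial slice, every development can be put into the gauge \eqref{eq:gauge}. It then solves the reduced system and \eqref{eq:match}, and the
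initial values of $(u,q)$ only depend on the data and an initial frame. Compatible data yield a smooth pair $(u^0,q^0)$ with $[\psi^0]=\sigma\kappa^0$ which
satisfies the reduced system and \eqref{eq:match} up to flat errors, and for which $\Theta$, $\Delta$ and $\chi$ are flat.
\end{lem}
\begin{proof}
We fix an isometry from $V$ onto $\RR\nu_\pm\oplus T\Sigma^\pm$. On $S$ it shall map $e_3$ to $n$, and $TS$ onto $TS$ in the same way from both sides. For
$p\in S$ we follow the geodesic of $h$ with velocity $Ne_0$ and transport $e_a$ parallelly. This defines $K^a{}_0$ as a function on $\Gamma$.
For $p\in\Sigma^\pm$ we then solve $\partial_tX=Ne_0$ and $\nabla_te_\nu=\omega^\mu{}_\nu(\partial_t)e_\mu$ with the matrix from \eqref{eq:gauge}.
By \eqref{eq:backgr} and the Gauss--Weingarten formulas, for $p\in S$ we recover the previous curves and frames, completed by $e_3=n$. So for small times $X$ is a
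diffeomorphism onto a neighborhood of the initial slice in $M^\pm$, and Lemma~\ref{lem:alg} applies. The data and the frame determine the spatial
components of $\theta$ and $\omega$ at $t=0$, as well as $W$ through the Gauss and Codazzi equations of the slice. The tensor $K$ is then given by
\eqref{eq:match} and $\operatorname{tr}K=0$.

For compatible data, we add a flat tensor to $g_+$ so that the junction conditions hold exactly. We repeat the construction with the actual forms $K^\pm$,
which differ from $K+c_\pm h$ by flat terms. A flat correction of $\psi^0$ finally gives $[\psi^0]=\sigma\kappa^0$.
\end{proof}

We fix finitely many vector fields which span $T\Sigma$. The set $\cP$ consists of $\partial_t$ and of these fields multiplied by $r$, so that its members
have about unit length for $\bar g$. The finite set $\cZ$ generates the vector fields on $\Sigma$ that are tangent to $S$. On $\Gamma$ only tangential fields
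are used. We write $\cP^j$ for a product of $j$ members of $\cP$, with summation over all such products in norms, and analogously $\cZ^j$. We put
\begin{gather*}
\|u\|^2=r^{-3}\|\psi\|^2_{L^2(\Sigma)}+r^{-2}\|\kappa\|_{L^2(S)}^2,\\
\nn{u}_m=\sum_{j\le m}\|\cP^ju\|,\qquad \bb{u}_m=\nn{u}_{m-1}+\nn{\partial_tu}_{m-1}
\end{gather*}
at a fixed time, and use the same norms for other tuples of fields on $\Sigma$ and $S$. Uniformly in $t$ we have the trace inequality
\begin{equation}\label{est:trace}
r^{-1}\|\psi_\pm\|_{L^2(S)}\le\epsilon\,\nn{\psi}_1+C_\epsilon\|\psi\|,\qquad \epsilon>0.
\end{equation}
On bounded time intervals and for $i+j\le m$, Sobolev's embedding gives
\begin{equation}\label{est:prod}
\begin{aligned}
\|\cP^if\,\cP^jf'\|&\le C\,\nn{f}_{\max\{m,2\}}\nn{f'}_m,\\
\|\cP^if\,\cP^jf'\|&\le C\,(\nn{f}_m\nn{f'}_{m-1}+\nn{f}_{m-1}\nn{f'}_m)\qquad\text{if } m\ge3 .
\end{aligned}
\end{equation}
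In \eqref{eq:ode}, $\partial_tq$ is a smooth function of $q$, $u$, the first derivatives of $\kappa$, and the traces of $\psi$. The $\nn{\cdot}_{m-1}$-norms of the last
three arguments are bounded by $C\nn{u}_m$. Hence \eqref{est:prod} and Gronwall's inequality give the following facts, where $t_0$ is the initial time.
If $\nn{u}_4\le R$, then on a time interval depending on $R$ and the initial values, $q$ exists, $\hat\theta$ stays in a fixed compact set of admissible values, and
\begin{equation}\label{est:q4}
\nn{q}_3\le\nn{q(t_0)}_3+1,\qquad \bb{q}_4\le C(R).
\end{equation}
For $m\ge5$, and for two solutions with the same initial value, we have
\begin{align}
\bb{q(t)}_m&\le C\Big(1+\nn{u(t)}_m+\int_{t_0}^t\nn{u}_m\,ds\Big),\label{est:qm}\\
\bb{(q-q')(t)}_1&\le C\sup_{[t_0,t]}\nn{u-u'}_1.\label{est:qdiff}
\end{align}
The constant in \eqref{est:qm} depends on the initial values and on bounds for $\nn{u}_{m-1}$ and $\bb{q}_{m-1}$.

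\section{Linear apriori estimates}\label{sec:lin}

Let $\theta$ be a smooth admissible coframe. For $u=(\psi,\kappa)$ with $[\psi]=\sigma\kappa$, the trace of $\im\psi$ is single-valued. We define
\[ Lu=\big(s^\mu e_\mu\psi,\ s^ae_a\kappa-J\im\psi\big)=:a\,\partial_tu+r\,b^i\partial_iu-\cJ u,\qquad \cJ u=(0,J\im\psi).\]
The matrix $a$ is positive definite because the slices are spacelike. The differential equations in \eqref{eq:dirac} take the form
\begin{equation}\label{eq:LB}
Lu+Bu=0,\qquad B=\big(s^\mu\omega(e_\mu),\ s^a\varpi(e_a)\big),
\end{equation}
where the connection forms act on all factors of $\cS$. Let $\varrho$ and $\varrho_h$ be the densities of $g$ and $h$ relative to $dt$ and the round measures. We set
\[ (u,u')=\re\int_\Sigma\langle\psi,\psi'\rangle\varrho+\sigma\int_S\langle\kappa,\kappa'\rangle\varrho_h,\qquad \cE(u)=(u,au).\]
The energy $\cE(u)$ is equivalent to $\|u\|^2$ since $\sigma>0$.

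\begin{lem}\label{lem:energy}
For smooth $u$ with $[\psi]=\sigma\kappa$ we have
\[ \frac d{dt}\cE(u)=2(u,Lu)+(u,B_0u),\qquad B_0=\big((\dv_ge_\mu)s^\mu,\ (\dv_he_a)s^a\big).\]
\end{lem}
\begin{proof}
We integrate the divergences of $\langle\psi,s^\mu\psi\rangle e_\mu$ and $\sigma\langle\kappa,s^a\kappa\rangle e_a$. On $\Gamma$ we have $e_a(x)=0$ and
$\varrho\,e_3(x)=\varrho_h$. Since $\langle\psi,s^3\psi\rangle=2\langle\im\psi,J\re\psi\rangle$, the first current produces the interface term
\[ \int_S[\langle\psi,s^3\psi\rangle]\,\varrho_h=2\sigma\int_S\langle\im\psi,J\kappa\rangle\varrho_h=-2(u,\cJ u).\]
This is the contribution of $\cJ$ to $2(u,Lu)$.
\end{proof}

We next recover all spatial derivatives from the time derivatives.

\begin{lem}\label{lem:ell}
Let $m\ge1$ and let $u$ be smooth with $[\psi]=\sigma\kappa$. Then
\[ \nn{u}_m\le C\Big(\|\partial_t^mu\|+\sum_{j\le m-1}\|L\cP^ju\|+\nn{u}_{m-1}\Big).\]
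Here the sum includes the products of $\partial_t$ and $r\cZ$, and for the other products only the first component of $L$ is taken. The constant depends on $m$,
on a compact set of admissible values containing $\hat\theta$, and on $\|\cP\hat\theta\|_\infty$, but not on $t$.
\end{lem}
\begin{proof}
1) Let $\psi$ be continuous across $S$. The spatial parts $e_j'$ of $e_1,e_2,e_3$ are dual to the restrictions of $\theta^1,\theta^2,\theta^3$ to the slice.
Since $s^js^l=\pm\ii s^k$ for distinct spatial indices, we have
\[ \Big(|s^je_j'\psi|^2-\sum\nolimits_j|e'_j\psi|^2\Big)\,\theta^1\wedge\theta^2\wedge\theta^3=\pm\sum\nolimits_k\langle d\psi\wedge\ii s^kd\psi\rangle\wedge\theta^k .\]
We apply Stokes' theorem on $\Sigma^\pm$. The boundary terms are the pullbacks of $\langle\psi,\ii s^kd\psi\rangle\wedge\theta^k$, and they cancel. The remaining terms
are bounded by $C\|\psi\|(\|\psi\|+\|r\partial\psi\|)$. Hence,
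\begin{equation}\label{est:garding}
\|r\partial\psi\|\le C\,(\|s^je_j'\psi\|+\|\psi\|).
\end{equation}
The same computation on $S$ gives the analogous bound for $\kappa$.

2) For general $u$ we apply \eqref{est:garding} to $\psi-\frac\sigma2\operatorname{sgn}(x)\zeta(x/r)\kappa$. It follows that
\begin{align*}
\nn{\psi}_1&\le C\,(\|\partial_tu\|+\|Lu\|+\|u\|+\nn{\kappa}_1),\\
\nn{\kappa}_1&\le C\,(\|\partial_tu\|+\|Lu\|+\|u\|+\|\cJ u\|).
\end{align*}
The term $\|\cJ u\|$ is absorbed by means of \eqref{est:trace}, which settles the case $m=1$.

3) Products of $m-1$ fields from $\{\partial_t\}\cup r\cZ$ preserve the jump condition. We apply step~2) to them, by downward induction on the number of
factors $\partial_t$. This bounds all derivatives with at most one factor $r\partial_x$ near $S$. The coefficient of $r\partial_x$ in $L$ is invertible. So the equation trades one
factor $r\partial_x$ for a tangential one, and a second induction finishes the proof.
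\end{proof}

In the rest of this section we work on a bounded interval $[t_0,t_1]$. The constants may depend on $t_1$ and on a compact set of admissible values containing $\hat\theta$.

\begin{prop}\label{prop:lin}
Let $u$ be smooth with $[\psi]=\sigma\kappa$ and $Lu=F$. For $1\le m\le4$ we have
\begin{equation}\label{est:lin4}
\nn{u(t)}_m\le C_0\big(\nn{u(t_0)}_m+\nn{F(t_0)}_{m-1}\big)+C\int_{t_0}^t(\nn{u}_m+\bb{F}_m)\,ds,
\end{equation}
where $C_0$ depends on $\sup\nn{q}_3$ and $C$ on $\sup\bb{q}_4$. For $m\ge5$ we have
\begin{equation}\label{est:linm}
\nn{u(t)}_m\le C+C\int_{t_0}^t(\nn{u}_m+\bb{F}_m+\bb{q}_m)\,ds,
\end{equation}
where $C$ depends on the derivatives of $u,F,q$ at $t_0$ and on $\sup(\nn{u}_{m-1}+\bb{q}_{m-1})$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:energy} to $\partial_t^mu$. The commutator $[\partial_t^m,L]u$ consists of products of derivatives of $\partial_t(a,rb)$ and of $\cP u$ of total
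order at most $m-1$. By \eqref{est:prod} it is bounded by $C\nn{u}_m$ for $m\le4$, and by $C(\nn{u}_m+\bb{q}_m)$ for $m\ge5$. This controls $\|\partial_t^mu\|$.
The commutators arising in Lemma~\ref{lem:ell} have one derivative less. They are bounded by $C_0\nn{u}_{m-1}$, respectively $C(1+\nn{q}_{m-1})$.
Finally, we estimate $\nn{F}_{m-1}$, $\nn{u}_{m-1}$ and $\nn{q}_{m-1}$ by their initial values and the integrals of their time derivatives.
\end{proof}

\begin{prop}\label{prop:exist}
For smooth flat $F$ there is a unique smooth flat function $u$ with $Lu=F$ and $[\psi]=\sigma\kappa$.
\end{prop}
\begin{proof}
Let $X$ be the real $L^2$-space of pairs $u$ and let $\cD$ consist of the pairs in $H^1(\Sigma^\pm)\times H^1(S)$ with $[\psi]=\sigma\kappa$. Write $L=a\partial_t+A(t)$.
For large $\lambda$, the operator $A(t)+\lambda a\colon\cD\to X$ is accretive and injective with closed range by the two lemmas.

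We check that its index is zero. Subtracting $\frac\sigma2\operatorname{sgn}(x)\zeta\kappa$ from $\psi$, we identify $\cD$ with $H^1(\Sigma)\times H^1(S)$.
Modulo compact operators, $A(t)$ is then triangular with the diagonal entries $s^je_j'$ on $\Sigma$ and on $S$. Up to terms of order zero, the second entry is elliptic
and formally skew-adjoint. The same holds for the first one if the coframe is smooth across $S$. The general case is deformed to this one by changing $\theta(\partial_x)$
linearly in a thin collar, and \eqref{est:garding} is valid along the deformation. So both entries have index zero.

Consequently, the operators $T(t)=-a^{-1}A(t)$ have the common domain $\cD$ and generate quasi-contractive semigroups for the smoothly varying norms $\cE^{1/2}$.
In this situation Kato's theorem yields a unique solution $u\in C^1(X)\cap C(\cD)$ of $u'=Tu+f$, $u(t_0)=0$, for each $f\in C^1(X)$. See \cite{Ka} and
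Theorems~5.4.8 and 5.5.3 in \cite{Pa}. We take $f=a^{-1}F$. The equation
\[ w'=Tw+T'(T-\lambda)^{-1}(w-f)+f'-\lambda f,\qquad w(t_0)=0,\]
is of the same type, and differentiation shows that $(T-\lambda)^{-1}(w-f)$ solves the previous one. Thus $u\in C^1(\cD)$. By iteration, $u$ is flat and belongs to
$C^\infty(\cD)$. The proof of Lemma~\ref{lem:ell}, with tangential difference quotients, gives the smoothness in space.
\end{proof}

\section{Local existence and uniqueness}\label{sec:local}

\begin{prop}\label{prop:local}
Let $(u^0,q^0)$ be smooth with $[\psi^0]=\sigma\kappa^0$ and admissible initial coframe. Assume that it solves the reduced system and \eqref{eq:match} up to errors which are flat at $t_0$.
Then the reduced system has a smooth solution $(u,q)$ on a maximal interval $[t_0,T_+)$ such that $(u-u^0,q-q^0)$ is flat. It is uniquely determined by its
initial value. If $T_+<\infty$, then $\nn{u}_4+\nn{q}_3$ is unbounded or $\hat\theta$ leaves every compact set of admissible values.
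\end{prop}
\begin{proof}
1) Let $u_k-u^0$ be smooth and flat and let $u_k$ satisfy the jump condition, starting with $u_0=u^0$. We solve \eqref{eq:gauge} and \eqref{eq:ode} for $u_k$ with the initial value $q^0(t_0)$.
The solution $q_k$ satisfies \eqref{eq:match}, and $q_k-q^0$ is flat. Let $L_k$ and $B_k$ be the corresponding operators. Since $L_ku^0+B_ku_k$ is flat,
Proposition~\ref{prop:exist} provides $u_{k+1}$ with $L_ku_{k+1}=-B_ku_k$ such that $u_{k+1}-u^0$ is flat.

Assume that $\nn{u_k}_4\le R$. By \eqref{est:q4}, for short times the constant $C_0$ in \eqref{est:lin4} does not depend on $R$, and $\bb{B_ku_k}_4\le C(R)$. Hence,
\[ \nn{u_{k+1}(t)}_4\le R_0+C(R)\int_{t_0}^t(1+\nn{u_{k+1}}_4)\,ds \]
with a number $R_0\ge\nn{u^0(t_0)}_4+1$ which is independent of $R$ and $k$. We take $R=2R_0$ and a short interval on which this bound is inherited by all iterates.
On the same interval, \eqref{est:linm} and \eqref{est:qm} bound all higher norms uniformly in $k$, by induction on $m$ and Gronwall's inequality.

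2) The difference $w_{k+1}=u_{k+1}-u_k$ satisfies
\[ L_kw_{k+1}=(L_{k-1}-L_k)u_k-B_ku_k+B_{k-1}u_{k-1}.\]
Estimate \eqref{est:lin4} for $m=1$ and \eqref{est:qdiff} give $\nn{w_{k+1}(t)}_1\le C\int_{t_0}^t\sup_{[t_0,s]}\nn{w_k}_1\,ds$. So the iterates converge, and by
interpolation they do so in $C^\infty$. The same estimate shows uniqueness.

3) Suppose that $T_+<\infty$ and that neither alternative occurs. Then $\bb{q}_4$ is bounded by \eqref{eq:ode}, and all higher norms are bounded by \eqref{est:linm} and \eqref{est:qm}.
The solution thus extends smoothly to $T_+$. Any smooth continuation that respects the jump condition satisfies our assumptions at $T_+$, which contradicts maximality.
\end{proof}

We have to show that such a solution satisfies the remaining equations. It turns out that the defects solve a system of the type \eqref{eq:dirac} again.

\begin{prop}\label{prop:constr}
Let $(u,q)$ be a smooth solution of the reduced system and \eqref{eq:match} on $[0,T]$. If $\Theta$, $\Delta$ and $\chi$ are flat, then they vanish.
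\end{prop}
\begin{proof}
By $\cL(\cdots)$ we denote expressions which are linear in the listed arguments, with smooth coefficients that may depend on the solution. We set
\[ \Xi=\DD\chi=-\DD\ph,\qquad \xi=[\cC,P]\kappa=\im\ph-\cC K .\]
Both fields are flat, and $C=\cL(\xi)$ by Lemma~\ref{lem:alg}.

1) The Bianchi identities for $\omega$ give $d^\omega\Theta=\Delta\wedge\theta$ and $d^\omega\Delta=\cL(\Xi,\Theta)$. We contract them with $\partial_t$ and use \eqref{eq:ode}, obtaining
\begin{equation}\label{eq:defect}
\partial_t(\Theta,\Delta)=\cL(\Theta,\Delta,\Xi,\zeta\xi,\zeta'\xi,\zeta D\xi).
\end{equation}

2) Let $\tilde\DD=\tilde s^\mu\nabla_\mu$ with $\tilde s^0=-s^0$ and $\tilde s^j=s^j$. The Ricci identity yields
\[ \tilde\DD\DD=\nabla^\mu\nabla_\mu+\tfrac12\tilde s^\mu s^\nu(R_{\mu\nu}-\Theta^\lambda_{\mu\nu}\nabla_\lambda),\]
and the first term commutes with $P$. Because of $\DD\psi=0$, we have $\tilde\DD\Xi=[\tilde\DD\DD,P]\psi$. Up to $\cL(\chi,\Theta,\Delta)$, this is a Lorentz
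equivariant polynomial of degree at most two in $\ph$ and $\bar\ph$ with values in $\Sym^2\CC^2$. It vanishes, since this representation does not occur in the symmetric square
of $\Sym^4\CC^2$ or in the other products. Therefore,
\begin{equation}\label{eq:Xi}
\tilde\DD\Xi=\cL(\chi,\Theta,\Delta).
\end{equation}

3) On $\Gamma$, \eqref{eq:match} implies $\nabla_a=D_a+\ii(K_{ab}+c_\pm h_{ab})X^b$ for real matrices $X^b$ commuting with $P$. The real matrices $Q^a=[\gamma^a,P]$ exchange the
two summands of $\cS$. Hence $Q^aX_a=0$ by Schur's lemma. We put $\mathsf K=Q^aK_{ab}X^b$. Then $\mathsf KK=0$, because it is an equivariant quadratic map from $\Sym^4\RR^2$ to $\Sym^2\RR^2$.
From $\DD\psi=0$ we infer $J^{-1}\Xi=Q^a\nabla_a\psi$ on $\Gamma$. Define $\Psi$ in $M^\pm$ by $\bar\Psi=J^{-1}\Xi-\ii\zeta\mathsf K\chi$. On $\Gamma$ it satisfies
\begin{equation}\label{eq:Psi}
\bar\Psi=Q^aD_a\psi+\ii\mathsf K\ph,\qquad\text{and thus}\qquad[\Psi]=\sigma Q^aD_a\kappa=\sigma\xi .
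\end{equation}
Using $\cC\kappa=\im\psi$ and \eqref{eq:Psi} on one side, we compute
\[ \cC\xi=[\cC^2,P]\kappa-Q^aD_a\im\psi=\im\Psi+\mathsf KE+[\cC^2,P]\kappa .\]
By \eqref{eq:match}, the torsion of $\varpi$ is $\cL(\Theta)$ and its curvature is $G+\cL(\Delta)$. The Ricci identity thus leads to
\begin{equation}\label{eq:xi}
\cC\xi-\im\Psi=\Pi(K,E)+\cL(P\kappa,\Theta,\Delta)
\end{equation}
with an equivariant polynomial $\Pi$ taking values in $\Sym^2\RR^2$. It consists of terms of degree 1, 2 and 3 in $K$ and of a term bilinear in $K$ and $E$. The former vanish,
as $\Sym^2\RR^2$ does not occur in the first three symmetric powers of $\Sym^4\RR^2$. The latter is a universal multiple of the commutator $KE-EK$.

To see that this multiple is zero, take a point and a spacelike unit vector $n$ in the Schwarzschild spacetime with $E\ne0$. By the Cauchy--Kovalevskaya theorem, there is a timelike minimal
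hypersurface through this point with normal $n$ and any prescribed tracefree $K$. The one-sided computation leading to \eqref{eq:xi} applies to it, and all terms except $\Pi$ vanish.
Since $E$ does not commute with every $K$, we conclude $\Pi=0$.

The complex conjugate of $\tilde s^\mu J$ is $J^{-1}s^\mu$. Equations \eqref{eq:Xi}--\eqref{eq:xi} therefore show that
\begin{equation}\label{eq:subs}
L(\Psi,\xi)=\big(\cL(\Psi,\chi,\nabla\chi,\Theta,\Delta),\ \cL(\xi,P\kappa,\Theta,\Delta)\big),\qquad[\Psi]=\sigma\xi .
\end{equation}
For $\Psi$ the factor $\Sym^3\CC^2$ of $\cS$ is replaced by its conjugate. This does not affect Section~\ref{sec:lin}, since the matrices in $L$ do not act on this factor.

4) We claim that
\begin{equation}\label{est:korn}
\nn{\chi}_{l+1}\le C\,(\nn{\Xi}_l+\|\chi\|)\qquad\text{for } l\in\{0,1\}.
\end{equation}
Use a frame whose first vector is normal to the slices. Then $(1-P)\Xi=(1-P)s^j\nabla_j\chi$ only contains spatial derivatives. By Schur's lemma its symbol is a multiple of the product
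$\Sym^2\CC^2\times\Sym^2\CC^2\to\Sym^4\CC^2$ of binary forms. The multiple is nonzero, as the $s^j$ have no invariant subspace of dimension three. So the symbol is injective for every
nonzero \emph{complex} covector. For such first order operators, $\|\chi\|_{H^{l+1}}$ is bounded by the $H^l$-norm of the image and $\|\chi\|_{L^2}$ on compact domains with smooth boundary, without any
boundary condition. (This is the theorem of Aronszajn and Smith \cite{Sm}, here a conformal Korn inequality.) The equation for $P\Xi$ provides the time derivatives, and \eqref{est:korn} follows.

5) Let $y=\nn{(\Psi,\xi)}_1+\|\chi\|+\|(\Theta,\Delta)\|$, where the last norm includes both traces on $S$. By \eqref{est:korn} we have $\nn{\chi}_2\le Cy$, and thus $\bb{P\kappa}_1\le Cy$
since $\sigma P\kappa=[\chi]$. Equation \eqref{eq:defect} and its trace yield $\|\partial_t(\Theta,\Delta)\|\le Cy$. So the right-hand side $F$ of \eqref{eq:subs} satisfies $\bb{F}_1\le Cy$.
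Estimate \eqref{est:lin4} now gives $y(t)\le C\int_0^ty\,ds$, whence $y=0$.
\end{proof}

\begin{cor}\label{cor:local}
Compatible data have a development on $[0,T_+)$ in the gauge \eqref{eq:gauge}, and the continuation criterion of Proposition~\ref{prop:local} holds for it.
Any two developments of the same data are isometric near the initial slice.
\end{cor}
\begin{proof}
We combine Lemma~\ref{lem:gauge} with the two propositions. As $\Theta=\Delta=0$, the connection $\omega$ is the Levi-Civita connection and $\operatorname{Ric}(g)=\Lambda_\pm g$.
The junction conditions are contained in \eqref{eq:match}. Two developments yield solutions of the reduced system with the same initial values, so that they coincide.
\end{proof}

\section{Global apriori estimates}\label{sec:global}

We now consider a development on $[0,T]$ in our gauge, so that $u=(\ph,K)$ and $Pu=0$. We combine $\theta$ and $\omega$ to a connection $\mathcal A=\theta+\omega$ with values in
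$\mathfrak{so}(1,4)$, where $e_\mu$ is identified with $(\Lambda_\pm/3)^{1/2}$ times the generator in the $(\mu,4)$-plane. Its curvature is $\cW$, and the connection $\bar{\mathcal A}$ of the bubble has curvature zero.
We set
\[ \alpha=\mathcal A-\bar{\mathcal A},\qquad\hat\alpha=r\alpha(\partial_i),\qquad\text{and note that}\qquad\alpha(\partial_t)=\zeta N\,\mathsf j(K^\cdot{}_0).\]
The norms $\nn{u}_m$ need not decay. Pointwise decay comes from the fields in $\cZ$, which are larger than those in $\cP$ by the factor $\e^t$. We thus define
\[ \cN_n=\sum_{l<n}\nn{\cZ^lu}_{n-l},\qquad\cV=\cP\cup\cZ .\]
Products of $n$ fields from $\cZ$ are omitted on purpose, since the coefficients on the wall are not regular enough for them. The order of the factors is irrelevant up to terms of lower order.
Near $S$ we use Sobolev's inequality on intervals of length $r$ in $x$ and the embedding $H^2(S)\subset L^\infty(S)$. Away from $S$ we use $H^2\subset L^\infty$. This gives
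\begin{equation}\label{est:sob}
\|\cV^ku\|_\infty\le C\,r\,\cN_{k+3}.
\end{equation}
The size of the coefficients is measured by
\[ \cQ=r\cN_{11}+\sum_{k\le7}\|\cV^k\hat\alpha\|_\infty+\sum_{k\le10}\Big(\|\cV^k(\hat\alpha,\partial_t\hat\alpha)\|_{L^2(\Sigma)}+\|\cV^k(\hat\alpha,\partial_t\hat\alpha)\|_{L^2(S)}\Big),\]
where the last term refers to the pullbacks to $S$. Observe that these $L^2$-norms carry no weight. Throughout we assume that $\cQ$ is small. Then $\hat\theta$ stays in a fixed compact set of
admissible values, and Lemma~\ref{lem:ell} holds with uniform constants. None of the constants below depends on $T$.

The coefficients in \eqref{eq:LB} are smooth functions of $r$, $p$, $\hat\alpha$ and $\zeta K$. So we can write
\begin{equation}\label{eq:split}
(a,b,B)=(a_\infty,b_\infty,B_\infty)+y_0+y_1.
\end{equation}
The first term is the limit for the bubble as $t\to\infty$, and it only depends on $p$. The remainder $y_0$ for the bubble is $O(r)$ with all derivatives. The term $y_1$ vanishes if $(\hat\alpha,K)=0$.
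By the chain rule and \eqref{est:sob}, $\cV^ky_1$ is bounded by $C\cQ$ in $L^\infty$ for $k\le7$. It is bounded by $C\cQ$ in the unweighted $L^2$-norms for $k\le10$, and for $k=11$ if one factor is $\partial_t$.

The next lemma is the mechanism behind the stability.

\begin{lem}\label{lem:mono}
Let $w$ be smooth with $Pw=0$ and satisfy the jump condition. For $j\ge0$ we have
\[ \frac d{dt}\cE(w)\le C(r+\cQ)\,\cE(w)+C\,\cE(w)^{1/2}\,\|Lw+(B+ja)w\| .\]
\end{lem}
\begin{proof}
The densities $\varrho$ and $\varrho_h$ are $r^{-3}$, respectively $r^{-2}$, times smooth functions of $(r,p,\hat\alpha)$. Up to an error $O(r+\cQ)$, the matrix $B_0$ in Lemma~\ref{lem:energy} is thus equal to
$3a_\infty$ on $\Sigma$ and to $2a_\infty$ on $S$. It suffices to show that
\begin{equation}\label{est:pos}
\re\langle\ph,B_\infty\ph\rangle=3\langle\ph,a_\infty\ph\rangle\ \text{ on }\Sigma,\qquad\langle K,B_\infty K\rangle\ge\langle K,a_\infty K\rangle\ \text{ on } S
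\end{equation}
for totally symmetric $\ph$ and $K$.

The boost in the $(0,i)$-plane acts on $\cS\subset(\CC^2)^{\otimes4}$ by $\frac12\sum_{l=1}^4s^i_{(l)}$, where $l$ indicates the factor. On $\Sym^2\CC^2$ we have $\sum_{i=1}^3s^i\otimes s^i=1$.
By \eqref{eq:backgr}, on $\Sigma$ the term $B_\infty\ph$ is an equivariant bilinear expression in $v$ and $\ph$. It is therefore a fixed multiple of $s^\mu v_\mu\ph=a_\infty\ph$. For $v=(1,0,0,0)$ we obtain
\[ B_\infty\ph=\frac12\sum_{i=1}^3\sum_{l=1}^4s^i_{(1)}s^i_{(l)}\ph=\Big(\frac32+\frac32\Big)\ph,\]
which proves the first claim. On $S$, the tangential part of $v$ is $(H,0,0)$ at $r=0$. So $a_\infty=H$ and
\[ B_\infty=H\Big(1+\frac12\sum_{l=2}^4\big(s^1_{(1)}s^1_{(l)}+s^2_{(1)}s^2_{(l)}\big)\Big).\]
On totally symmetric spinors each inner bracket acts as $1-s^3_{(1)}s^3_{(l)}\ge0$. This gives the second claim.
\end{proof}

\begin{prop}\label{prop:u}
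Let $\delta\in(0,\frac14)$. There are constants $\rho,C>0$ with the following property. If $\cQ\le\rho$ on $[0,T]$ and $\cQ(0)\le\ep$, then
\[ \cN_7(t)\le C\ep\,\e^{\delta t},\qquad\cN_{11}(t)\le C\ep\,\e^{(\frac12+\delta)t}\qquad\text{for } t\in[0,T].\]
\end{prop}
\begin{proof}
Let $(n,\mu)$ be $(7,\delta)$ or $(11,\frac12+\delta)$. We set $\mathcal R=\rho\cN_7$ in the first case and $\mathcal R=\rho\cN_{11}+\rho\,\e^{t/2}\cN_7$ in the second one, and put
\[ Y=\ep+\sup_{t\in[0,T]}\e^{-\mu t}\mathcal R(t).\]

1) Below we meet products $\cV^iy_1\,\cV^ku$ with $i,k\le n$ and $i+k\le n+1$. In them at most $n-1$ factors of $\cV^k$ belong to $\cZ$, and $\cV^i$ contains $\partial_t$ if $i=n$. If $i\le7$, the product is bounded
by $C\rho\cN_n$ in $\|\cdot\|$. Otherwise $n=11$ and $k\le4$. Then $\|\cV^iy_1\|\le C\rho\,\e^{3t/2}$, and $\|\cV^ku\|_\infty\le C\e^{-t}\cN_7$ by \eqref{est:sob}. In all cases,
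\begin{equation}\label{est:err}
\|\cV^iy_1\,\cV^ku\|\le C\mathcal R\le CY\e^{\mu t}.
\end{equation}

2) We show that
\begin{equation}\label{est:ind}
\nn{\cZ^lu}_j\le CY\e^{\mu t}\qquad\text{for } l<n,\ \ l+j\le n,
\end{equation}
by induction on $l$ and, for fixed $l$, on $j$. The hypothesis thus bounds $\nn{\cZ^lu}_{j-1}$ and $\nn{\cZ^{l'}u}_{j+1}$ for $l'<l$. Let $w=\partial_t^j\cZ^lu$ for a fixed product $\cZ^l$.
It satisfies $Pw=0$ and the jump condition.

Let $j\ge1$ and $i\le j-1$. We apply $\cP^i\cZ^l$ to \eqref{eq:LB}. Tangential derivatives commute with $\cJ$. The terms in $L\cP^i\cZ^lu$ without $y_1$ are covered by the induction hypothesis, and the others by \eqref{est:err}.
Lemma~\ref{lem:ell} hence implies
\begin{equation}\label{est:ell-glob}
\nn{\cZ^lu}_j\le C\sum\cE(w)^{1/2}+CY\e^{\mu t},
\end{equation}
where we sum over the products $\cZ^l$. For $j=0$ this is trivial.

To estimate $\cE(w)$ we apply $(\partial_t+1)^j\cZ^l$ to \eqref{eq:LB}. The shift is chosen because
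\[ (\partial_t+1)^j(rf)=r\partial_t^jf,\qquad(\partial_t+1)^j\partial_t=\partial_t^{j+1}+j\partial_t^j+\text{lower order}.\]
So the factor $r$ in $L$ produces no commutator. We arrive at $Lw+(B+ja)w=F$, where $F$ is a sum of terms of the following kinds.
\begin{enumerate}
\item[(a)] Bounded multiples of $\partial_t^i\cZ^lu$ with $i<j$, or of $\cP^i\cZ^{l'}u$ with $l'<l$ and $i\le j+1$. The latter include all terms in which a field from $\cZ$ is commuted with the operator of the bubble.
They are bounded by $CY\e^{\mu t}$ by the induction hypothesis.
\item[(b)] Multiples of the traces $\cJ\partial_t^i\cZ^lu$ with $i<j$. By \eqref{est:trace}, they are bounded by $\epsilon\nn{\cZ^lu}_j+C_\epsilon Y\e^{\mu t}$.
\item[(c)] Terms with time derivatives of $y_0$ and all $l$ fields $\cZ$ on $u$. They are bounded by $Cr\nn{\cZ^lu}_j$.
\item[(d)] The products from step~1). Here we use that $j\ge1$ if $l+j=n$.
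\end{enumerate}
We insert \eqref{est:ell-glob} and fix a small $\epsilon>0$. The term $\cQ\,\cE(w)^{1/2}$ is at most $C\mathcal R$. For $f=\sum\cE(w)^{1/2}$, Lemma~\ref{lem:mono} then yields
\[ f'\le\Big(\frac\delta2+C\e^{-t}\Big)f+CY\e^{\mu t},\qquad f(0)\le C\ep .\]
Since $\mu\ge\delta$, Gronwall's inequality gives $f\le CY\e^{\mu t}$. Now \eqref{est:ind} follows from \eqref{est:ell-glob}.

3) Summing \eqref{est:ind}, we obtain $\sup\e^{-\mu t}\cN_n\le CY$, where $C$ does not depend on $\rho$. For $n=7$ and small $\rho$, the term $\mathcal R$ can be absorbed, which proves the first estimate. For $n=11$ this estimate gives
$\e^{t/2}\cN_7\le C\ep\,\e^{\mu t}$, and we absorb the rest of $\mathcal R$ in the same way.
\end{proof}

We do not expect that $\hat\alpha$ decays, because perturbations freeze outside the horizon. But it stays small.

\begin{prop}\label{prop:coeff}
In the setting of Proposition~\ref{prop:u}, we have $\cQ\le C\ep$ on $[0,T]$.
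\end{prop}
\begin{proof}
1) By Proposition~\ref{prop:u}, the function $r\cN_{11}\le C\ep\,\e^{-(\frac12-\delta)t}$ is bounded and integrable by $C\ep$. We subtract the curvature equations of $\mathcal A$ and $\bar{\mathcal A}$, contract with $\partial_t$, and multiply by $r$.
With $\alpha_t=\alpha(\partial_t)$ and $\mathsf Y=\lim_{t\to\infty}\bar{\mathcal A}(\partial_t)$, this gives
\begin{equation}\label{eq:alpha}
\begin{aligned}
\partial_t\hat\alpha+(1+\ad\mathsf Y)\hat\alpha=F:={}&[\mathsf Y-\bar{\mathcal A}(\partial_t),\hat\alpha]+r\partial_i\alpha_t\\
&+[r\bar{\mathcal A}(\partial_i)+\hat\alpha,\alpha_t]+r\cW(\partial_t,\partial_i).
\end{aligned}
\end{equation}
The first coefficient in $F$ is $O(r)$ with all derivatives, and the last term is bilinear in $\ph$ and $\hat\theta$.

By \eqref{eq:backgr}, the element $\mathsf Y$ is $N$ times the sum of $e_0$ and a boost of size $|c_\pm\nabla z|$. It is thus a boost in $\mathfrak{so}(1,4)$ whose squared size is
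\[ N^2\big(\Lambda_\pm/3+c_\pm^2(1-z^2)\big)=N^2(H^2-c_\pm^2z^2)=1\]
at $r=0$, see \eqref{eq:N}. Therefore $(\ad\mathsf Y)^3=\ad\mathsf Y$ and
\[ \e^{-s(1+\ad\mathsf Y)}=\e^{-s}\big(1-\sinh s\,\ad\mathsf Y+(\cosh s-1)(\ad\mathsf Y)^2\big).\]
This function and all its spatial derivatives are bounded for $s\ge0$.

2) Let $|\cdot|$ be the sum of the $L^\infty$-norms of the products $\cV^k$ with $k\le7$ and of the unweighted $L^2$-norms on $\Sigma$ and $S$ of those with $k\le10$. We write $|\cdot|'$ if only spatial fields are admitted.
We claim that
\begin{equation}\label{est:F}
|\ph|+|\alpha_t|+|r\partial_i\alpha_t|\le C\,r\cN_{11}.
\end{equation}
For the $L^\infty$-norms this is \eqref{est:sob} with $k\le8$. For the $L^2$-norms it follows from the definition of $\cN_{11}$, since the additional derivative on $\alpha_t$ belongs to $\cP$. For the trace of $\ph$ we use \eqref{est:trace}.
In any product with at most ten derivatives, one factor carries at most five and can be estimated in $L^\infty$. Hence $|F|'\le Cr|\hat\alpha|'+Cr\cN_{11}$, and likewise for $|\cdot|$.

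A spatial product $\cV^k$ is a power of $r$ times an operator that does not depend on time, and $r$ decreases. Differentiating Duhamel's formula for \eqref{eq:alpha}, we thus infer
\[ |\hat\alpha(t)|'\le C\ep+C\int_0^t\big(r|\hat\alpha|'+r\cN_{11}\big)\,ds .\]
Gronwall's inequality yields $|\hat\alpha|'\le C\ep$. The time derivatives occurring in $\cQ$ are then bounded by $C\ep$ inductively, by means of \eqref{eq:alpha} and \eqref{est:F}.
\end{proof}

\section{Global existence and decay}\label{sec:main}

We can now prove the main result. By a \emph{geodesic} we mean a curve whose velocity has locally Lipschitz frame components and is parallel almost everywhere. On $\Gamma$ we admit any convex combination of the two
one-sided connections. The bubble has the data $g^0_\pm=(H-c_\pm z)^{-2}g_\Sigma$, $k_\pm=0$ and $\eta_\pm=0$.

\begin{thm}\label{thm:main}
Let $\sigma>0$, $\Lambda_\pm>0$ and $\delta\in(0,\frac14)$. There are constants $\ep_0,C>0$ such that the following assertions hold for all smooth compatible data $(g^0_\pm,k_\pm,\eta_\pm)$ whose distance in $C^{14}$ to the data of the
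bubble is at most $\ep\le\ep_0$.

\smallskip
{\rm(1)} The data have a smooth development on $[0,\infty)\times\Sigma$ with wall $[0,\infty)\times S$. It is unique in the sense of Corollary~\ref{cor:local}. In the gauge \eqref{eq:gauge}, the components of $\theta-\bar\theta$ and
$\omega-\bar\omega$ in the frame of the bubble are bounded by $C\ep$ for all times.

\smallskip
{\rm(2)} The frame components of the Weyl tensor and of $K=K^\pm-c_\pm h$ satisfy
\[ |\cV^kW|+|\cV^kK|\le C\ep\,\e^{-(1-\delta)t}\qquad\text{for } k\le4 .\]
In particular, the curvature tensors of $M^\pm$ and $\Gamma$ converge to those of de Sitter spaces with the curvatures $\Lambda_\pm/3$ and $H^2$.

\smallskip
{\rm(3)} The spacetime and the wall $(\Gamma,h)$ are future causally geodesically complete.
\end{thm}
\begin{proof}
1) The initial frame in Lemma~\ref{lem:gauge} can be chosen $C\ep$-close in $C^{14}$ to that of the bubble. To this end we extend its prescribed values from $S$ and project onto the isometries. Then $u$ and $\hat\alpha$ are bounded by $C\ep$
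in $C^{12}$ at $t=0$. Computing the time derivatives from the reduced system, we obtain $\cQ(0)\le C\ep$.

Take the development on $[0,T_+)$ from Corollary~\ref{cor:local} and the number $\rho$ from Proposition~\ref{prop:u}. On each interval $[0,T]$ with $\cQ\le\rho$, Proposition~\ref{prop:coeff} gives $\cQ\le C\ep\le\rho/2$ if $\ep_0$ is small.
By continuity, $\cQ\le C\ep$ on $[0,T_+)$. So $\hat\theta$ stays in a compact set of admissible values, and $\nn{u}_4+\nn{q}_3$ is bounded on bounded intervals. It follows that $T_+=\infty$, and (1) is shown.
Assertion (2) is a consequence of \eqref{est:sob}, the bound on $\cN_7$, and the formula for $G$.

2) Let $U$ be the velocity of a future directed causal geodesic with affine parameter $s$. Then $|U^j|\le U^0$, and $c_0U^0\le U(t)\le CU^0$ for a constant $c_0>0$, as the slices are uniformly spacelike.
By \eqref{eq:backgr} and (1), both one-sided connections satisfy
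\[ -\omega^0{}_\nu(U)U^\nu=-U^0\,U(t)-g(U,U)\,e_0(t)+O(r+\ep)\,(U^0)^2 .\]
The number $g(U,U)$ is constant. Hence,
\[ \frac{dU^0}{ds}\le-\big(c_0-C(r+\ep)\big)(U^0)^2+C\,|g(U,U)| \]
almost everywhere. This first gives $dU^0/dt\le CU^0$, so that $U^0$ is bounded while $t$ is bounded. For large $t$ and small $\ep_0$ the bracket exceeds $c_0/2$, and thus $U^0$ is bounded for all times.
So $t$ grows at most linearly in $s$, and the geodesic stays in a compact set with bounded velocity on bounded parameter intervals. In view of \eqref{eq:match}, the same inequality holds for the geodesics of $h$. This proves (3).
\end{proof}

\begin{rem}
Beyond the vacuum constraints, compatibility only restricts the jets of the data at $S$. We sketch how the gluing method of \cite{Co} and \cite{ChD} provides data without spherical symmetry. This construction is not used in the proofs above.
In one cap we add to $g^0_\pm$ a small compactly supported transverse traceless tensor which is even under the point reflection at the pole. Near $S$ we replace the metric by the Schwarzschild--de Sitter metric of a small mass $m$.
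A compactly supported correction restores the scalar curvature up to a one-dimensional obstruction, which is removed by the choice of $m$. After a slight shift of the wall, the data near $S$ are those of a spherical solution from \cite{BKT}.
The gravitational wave then reaches the wall at a later time.
\end{rem}

\begin{rem}
The assumption $\Lambda_\pm>0$ makes the slices uniformly spacelike, and $\sigma>0$ makes the energy positive. Our proof does not cover a bubble with a Minkowski or anti-de Sitter side.
\end{rem}

\end{document}
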